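\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{trace}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Smooth Dependence Past Singularities]{Stability and Smooth Dependence in Mean Curvature Flow Past Singularities}
\author{Claude}
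\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the mean curvature flow of a closed hypersurface in $\RR^{n+1}$.
We prove that if the singularities are all shrinking spheres and cylinders
(as they are if the hypersurface is mean convex), then the flow depends in a
$C^\infty$ way on the initial hypersurface, after the singular times as well
as before them. We also prove, in all dimensions and with no assumption about
multiplicity or regularity of tangent flows, that these are exactly the flows
whose spacetime tracks are Lipschitz stable. Finally, we show that mean convex
flows with surgery converge to the weak flow faster than any power of the
surgery scale.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth, closed, embedded hypersurface in $\RR^{n+1}$, $n\ge2$.
Until the first singular time, the mean curvature flow of $M$ depends smoothly
on $M$. At a singular time the topology may change, and it may change in
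different ways for initial surfaces that are arbitrarily close together. One
would expect such events to leave a mark on the way that the later surfaces
depend on $M$. In this paper we show that spherical and cylindrical
singularities leave no mark on any derivative.

By a \emph{flow} we mean a unit-regular integral Brakke flow starting from such
an $M$. We use the same letter for a flow and for its track (its support in
spacetime). A singular point is \emph{cylindrical} if some tangent flow there
is a multiplicity one shrinking $\Ss^k\times\RR^{n-k}$ with $1\le k\le n$.

\begin{theorem}\label{IntroSmooth}
Let $M^p$, $p\in\RR^d$, be a smooth family of closed embedded hypersurfaces.
Suppose that $M^0$ has a flow whose singularities in the time interval $[0,T]$
are all cylindrical.

Then for $p$ near $0$, the surface $M^p$ has a unique flow $\MM^p$ up to time
$T$, and near each regular point these flows are given, in suitable
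coordinates, by
\[
   x_{n+1}=v(p,x_1,\dots,x_n,t)
\]
where $v$ is a $C^\infty$ function of all its variables.
\end{theorem}

The derivatives with respect to $p$ are found by solving linear equations on
the regular part of the flow. No boundary condition is needed at the singular
set, other than polynomial growth. See Theorem~\ref{main}. The singularities
may be degenerate, and they need not be isolated.

\begin{corollary}\label{IntroConvex}
The conclusion of Theorem~\ref{IntroSmooth} holds for every $T$ if $M^0$ is
mean convex. It also holds for every $T$ if $M^0$ belongs to a certain open,
dense set of surfaces in $\RR^3$.
\end{corollary}

The corollary follows because the singularities are known to be cylindrical in
those cases. See \cite{W-Size,W-Nature,W-Subsequent} for the first, and
\cite{CCMS,CCS,BK-Multiplicity} for the second. For example, consider a family
of mean convex dumbbells passing through a degenerate neckpinch (compare
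\cite{AAG}). For some parameters a bulb pinches off, and for others it retracts
without any singularity. According to the corollary, the surviving surface
varies smoothly through the transition.

Theorem~\ref{IntroSmooth} also gives a regularity theorem for the level set
equation of \cite{CGG,ES}:

\begin{corollary}\label{IntroLevel}
Let $u$ be the viscosity solution of the level set equation with smooth initial
function $u_0$, constant outside a compact set. Suppose that $0$ is a regular
value of $u_0$, and that $\{u_0=0\}$ has a flow with only cylindrical
singularities in $[0,T]$. Then for $|s|$ small, $u$ is $C^\infty$ near every
regular point of the flow $\{u=s\}$, $0\le t\le T$.
\end{corollary}

The reader may wonder whether other singularities could be allowed. In general
they cannot, since level set flow can fatten \cite{IW}, and then the dependence
is not even continuous. In fact, stability characterizes the cylindrical
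singularities. In the following theorem, distance is Euclidean distance in
$\RR^{n+1}\times\RR$.

\begin{theorem}\label{IntroStable}
Let $\MM$ be a flow starting from $M$. For small $s>0$, let $M^s$ be the
parallel hypersurface at distance $s$ on one side of $M$, and let $Z^s$ be the
track of its level set flow. The following are equivalent:
\begin{enumerate}[\upshape (1)]
\item The singularities of $\MM$ in $[0,T]$ are all cylindrical.
\item There is a $C$ such that for all small $s$, the part of each of the
tracks $\MM$ and $Z^s$ in $\{t\le T\}$ lies within distance $Cs$ of the other
track.
\item There are a $C$ and a sequence $s_i\to0$ such that $\MM\cap\{t\le T\}$
lies within distance $Cs_i$ of $Z^{s_i}$.
\end{enumerate}
\end{theorem}

Thus a flow that passes the weak test (3) is automatically stable to infinite
order. Here is some background. White \cite{W-Change} used topological change
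to show that every $\Ss^k\times\RR^{n-k}$ occurs for an open set of initial
surfaces. He suggested, in line with a conjecture of Huisken, that all other
singularities can be perturbed away, and he singled out planes of higher
multiplicity as the basic case. Colding and Minicozzi \cite{CM-Generic} proved
that spheres and cylinders are the only entropy-stable singularity models
among smooth shrinkers. Theorem~\ref{IntroStable} is a nonlinear counterpart
of that result for the flow itself, and it covers higher multiplicity and
singular shrinkers. It does \emph{not} say that the unstable flows are
non-generic. That is known in $\RR^3$, and under entropy bounds in $\RR^4$,
$\RR^5$ and $\RR^6$ \cite{CMS}, but we do not prove it here in any new case.

The same estimates apply to flows with surgery \cite{HS,BH,HK-Surgery}. Lauer
\cite{Lauer} and Head \cite{Head} proved that such flows converge to the level
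set flow as the surgery scale $\rho$ tends to $0$. In
Section~\ref{surgery-section} we show that on compact subsets of the regular
part, the error is $O(\rho^m)$ for every $m$.

The proofs rest on one fact about the linearized flow (Theorem~\ref{weights}):
for every $N\ge2$, it has a strict supersolution comparable to the $N^{\rm th}$
power of the curvature. Hence whatever happens at scale $\rho$ affects the
regular part by at most $O(\rho^N)$. Near the singular set, it is then enough
to confine the nearby flows crudely between two time translates of the given
one.

For flows with cylindrical singularities, uniqueness, and hence continuous
dependence, follows from the work of Hershkovits and White
\cite{HW-Nonfattening} together with the mean convex neighborhood theorems of
\cite{CHH,CHHW,BL}. In the mean convex case, Lipschitz dependence is an easy
consequence of the avoidance principle. As far as we know, higher order
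dependence past a singular time has not been proved before in either setting.
Second derivatives of the level set function are studied in
\cite{CM-Arrival,CM-Level}, and the effect of perturbations on the singularities
themselves is studied in \cite{SX,Sz,DHS}.

We rely heavily on the recent preprint of Bamler and Lai \cite{BL}; what we
need from it is stated in Proposition~\ref{BL}. The idea of weighting a
linearized flow by a power of the curvature, and of reducing the resulting
estimate to a vanishing theorem on ancient solutions, comes from the work of
Bamler and Kleiner on Ricci flow \cite{BK-Ricci}. Joining a barrier in the
smooth region to the local arrival time goes back to \cite{HW-Nonfattening}.
Section~\ref{instability-section} uses the two-point computation of
\cite{Andrews,ALM}.

\section{Preliminaries}\label{prelim}

In this section, we collect the facts about weak flows and about cylindrical
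singularities that we will use.

Every $M$ has a flow \cite{Ilmanen}. If the initial surfaces of a sequence of
flows converge smoothly, then a subsequence converges to a flow, and the
convergence is smooth near the regular points of the limit
\cite{Ilmanen,W-Regularity,SW}. Points of Gaussian density $1$ are regular.

A closed set $Z$ in spacetime is a \emph{weak set flow} if, whenever $F$ is
smooth and $F|Z\cap\{t\le t_0\}$ has a local minimum at a point $(x_0,t_0)$
after the initial time, then at that point
\begin{equation}\label{barrier}
   \partial_tF\le \tr(D^2F|\Pi)
\end{equation}
for some hyperplane $\Pi$, where $\Pi=(\nabla F)^\perp$ if $\nabla F\neq0$.
Tracks of flows are weak set flows, and the level set flow is the largest weak
set flow with a given initial set. Each point of a weak set flow after the
initial time is a limit of points at earlier times. We also have the
\emph{avoidance principle}: if $U$ is bounded and open, then two weak set flows
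that are disjoint on the parabolic boundary of $U\times[a,b]$ are disjoint in
$U\times[a,b]$. In particular, the distance between compact weak set flows is
nondecreasing. See \cite{CGG,ES,Ilmanen,HW-Avoidance}.

An ancient unit-regular integral Brakke flow is a \emph{model} if its tangent
flow at $-\infty$ is a multiplicity one shrinking sphere or cylinder.

\begin{proposition}[Bamler--Lai {\cite[\S\S1.2--1.3]{BL}}]\label{BL}
\leavevmode
\begin{enumerate}[\upshape (1)]
\item Every model is convex and noncollapsed. For each $t$ before its
extinction time (if any), it is smooth with bounded curvature on
$(-\infty,t]$. A limit of models is a model, a plane, or the empty flow.
\item For every $\eps>0$ there is a $\delta>0$ with the following property.
Suppose that the time $t_0$ slice of a flow, translated by $-x_0$ and dilated
by $1/r$, is $\delta$-close in $C^{[1/\delta]}(\BB(0,1/\delta))$ to a rotation
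of $\Ss^k(\sqrt{2k})\times\RR^{n-k}$. Then in
\[
   \BB(x_0,r/\eps)\times[t_0,t_0+r^2/\eps],
\]
the track is the graph $t=u(x)$ of a continuous function on the region enclosed
by that slice, the measures are $\HH^n$ restricted to the slices, and the
singular points are all cylindrical. At each regular point there, $H\ne0$, and
the flow, centered at that point and dilated by $|H|$, is $\eps$-close to a
model in $C^{[1/\eps]}(\BB(0,1/\eps)\times[-1/\eps,0])$.
\end{enumerate}
\end{proposition}

\begin{definition}
A \emph{cylindrical family} is a set $\FF$ of flows that have only cylindrical
singularities in $[0,T]$, such that every sequence in $\FF$ has a subsequence
that converges to a member of $\FF$, with smooth convergence of the initial
surfaces.
\end{definition}

A single flow with cylindrical singularities is an example. By
Proposition~\ref{BL}(2) and compactness, a cylindrical family on $[0,T]$ is
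also one on $[0,T']$ for some $T'>T$. Fix such a $T'$. From now on, constants
may depend on $\FF$, but not on the flow $\MM\in\FF$.

Let $\Rr$ be the set of regular points of $\MM$ with $0\le t\le T'$. The
singular set has Hausdorff dimension at most $n-1$ \cite{W-Stratification}, so
its complement in $\RR^{n+1}\times[0,T']$ is simply connected. Thus the slices
of $\Rr$ have a unit normal $\nu$ that is continuous on $\Rr$. We write $H\nu$
for the mean curvature vector and $\partial_t$ for the time derivative along
normal trajectories. Let
\[
    h=\sqrt{1+H^2}
\]
on $\Rr$, and let $h=\infty$ at singular points.

\begin{proposition}\label{structure}
There are positive constants $c_0$, $h_0$, and $C_k$ such that the following
hold.
\begin{enumerate}[\upshape (1)]
\item In a parabolic ball of radius comparable to $1/h(X)$ about any $X\in\Rr$,
the flow is a single smooth graph with $|\nabla^kA|\le C_kh^{k+1}$. The sets
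$\{h\le\Lambda\}$ are compact, and the map $(x,t,r)\mapsto(x+r\nu,t)$ is an
embedding of $\{|r|\le c_0/h\}$. We call its image the \emph{tube}.
\item On a neighborhood of $\{h\ge h_0\}$ of uniform size, there is a
continuous function $\theta$, locally of the form $t-u(x)$, whose zero set is
$\MM$. In the part of the tube over $\{h\ge h_0\}$,
\begin{equation}\label{time-and-distance}
    \frac{|r|}{2h}\le|\theta|\le\frac{2|r|}{h}.
\end{equation}
\item Let $X_i$ be regular points of flows in $\FF$ with $h(X_i)\to\infty$.
Center the flows at $X_i$ and dilate by $h(X_i)$. Then a subsequence converges
smoothly on compact subsets of $\{t\le0\}$ to an ancient flow on which (for a
suitable normal) $H(0,0)=1$, $H$ is positive and bounded, and
$|\nabla H|\le CH^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_i$ be regular points of flows in $\FF$. After passing to a subsequence,
the flows converge to some $\MM\in\FF$ and $X_i\to X\in\MM$. If $X$ is regular,
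the convergence is smooth near $X$. If $X$ is singular, then for each $\eps$,
Proposition~\ref{BL}(2) applies to all but finitely many of the flows on a
fixed neighborhood of $X$. This gives the function $u$, and it shows that the
flows dilated by $|H(X_i)|$ are $\eps_i$-close to models, where $\eps_i\to0$.
Noncollapsed ancient flows are noncollapsed with a universal constant
\cite{HK-Inscribed}, so by the local curvature estimate and the global
convergence theorem of \cite{HK-Convex}, these models satisfy
$|\nabla^kA|\le C_kH^{k+1}$ and subconverge smoothly for $t\le0$. By
Proposition~\ref{BL}(1), the limit is a model, so it has bounded curvature.
Local regularity extends the bounds forward for a time comparable to
$|H(X_i)|^{-2}$; as $X$ is singular, it follows that $|H(X_i)|\to\infty$. This
proves (1) and (3). Inequality~\eqref{time-and-distance} holds for small $c_0$
because the surface moves with speed close to $h$ near a point where
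$h\ge h_0$.
\end{proof}

Finally, we recall the equation for normal graphs. Let
\[
    \PP=\partial_t-\Delta-|A|^2,
    \qquad
    \|f\|=h|f|+|\nabla f|+h^{-1}|\nabla^2f|.
\]
(Thus $\|f\|$ is a function on $\Rr$.) Where $\|f\|$ is small, the graph $r=f$
moves by mean curvature if and only if
\[
    \PP f=Q(f),\qquad
    Q(f)=h\,G\big(hf,\nabla f,h^{-1}\nabla^2f;\,h^{-1}A,h^{-2}\nabla A\big).
\]
Here $G$ is a fixed smooth function that vanishes to second order in its first
three arguments. Consequently
\begin{equation}\label{Q-estimate}
    |Q(f)-Q(g)|\le Ch\,(\|f\|+\|g\|)\,\|f-g\|.
\end{equation}
By~\eqref{barrier}, if a weak set flow lies locally in $\{r\le f\}$ up to a
certain time and touches the graph at that time, then $\PP f\le Q(f)$ at the
point of contact. If it lies in $\{r\ge f\}$, the inequality is reversed.

\section{The Main Theorem}

We say that a smooth function $f$ on $\Rr$ has \emph{order} $a$ if
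\[
    |\nabla^k\partial_t^lf|\le C_{k,l}\,h^{a+k+2l}
\]
for all $k$ and $l$. For example, $h$ has order $1$.

\begin{theorem}\label{main}
Let $\MM$ belong to a cylindrical family, and let $M$ be its initial surface.
\begin{enumerate}[\upshape (1)]
\item There are constants $C$ and $\delta_0>0$ such that a weak set flow that
starts within distance $\delta\le\delta_0$ of $M$ stays within spacetime
distance $C\delta$ of $\MM$ for $t\le T$.
\item Let $g_q$, $q\in\RR^d$, be a smooth family of functions on $M$ with
$g_0=0$. There are unique functions $f_\alpha$ of finite order on $\Rr$ such
that $\sum_{|\alpha|\ge1}q^\alpha f_\alpha$ is a formal solution of
$\PP f=Q(f)$ whose initial value is the Taylor series of $g_q$. Let $P_q$ be
the sum of the terms with $|\alpha|\le m$, and let $Z$ be a weak set flow
starting from the graph of $g_q$. Then for each $\Lambda_0$ and for $|q|$
small, every point of $Z$ in the tube over $\{h\le\Lambda_0,\ t\le T\}$
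satisfies
\[
    |r-P_q|\le C|q|^{m+1}.
\]
Here $C$, the bound on $|q|$, and the bounds for the $f_\alpha$ depend only on
the family, on $m$ and $\Lambda_0$, and on bounds for the derivatives of $g$.
\end{enumerate}
\end{theorem}

The theorem is proved in Section~\ref{barrier-section}. We now deduce its
consequences.

\begin{corollary}\label{unique}
If $M$ has a flow $\MM$ with only cylindrical singularities in $[0,T]$, then on
that interval $\MM$ is the only flow starting from $M$, and its track is the
level set flow of $M$.
\end{corollary}

\begin{proof}
The last assertion is Theorem~\ref{main}(1) with $\delta=0$. Let $\MM'$ be
another flow, and let $t_1\le T$ be the largest time such that the two agree on
$[0,t_1)$. Densities and backward tangent flows at time $t_1$ depend only on
earlier times, so each point of $\MM'$ at time $t_1$ is regular or cylindrical.
By Proposition~\ref{BL}(2), both flows have only cylindrical singularities on
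some longer interval $[0,t_2]$. There each track is the level set flow, and the
measures are $\HH^n$ restricted to the slices. So the flows agree up to time
$t_2$, and therefore $t_1=T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{IntroSmooth}]
By Corollary~\ref{unique} and compactness, flows starting from $M^p$ converge
to $\MM^0$ on $[0,T']$ as $p\to0$. By Proposition~\ref{BL}(2), if $\eta$ is
small, then the flows starting from the $M^p$ with $|p|\le\eta$ form a
cylindrical family. In particular, they are unique.

Let $|p_0|<\eta$ and let $X_0$ be a regular point of $\MM^{p_0}$. For $p$ near
$p_0$, the flow $\MM^p$ is a graph $x_{n+1}=v(p,z)$ near $X_0$, where
$z=(x_1,\dots,x_n,t)$. The function $v$ is continuous, and its derivatives with
respect to $z$ are bounded.

Write $M^{p+q}$ as the graph of a function $g_q$ over $M^p$, and apply
Theorem~\ref{main}(2) to $\MM^p$. Near $X_0$, the graph of $P_q$ has the form
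$x_{n+1}=v_p(q,z)$, where the derivatives of $v_p$ with respect to $q$ are
bounded independently of $p$. Also,
\[
    |v(p+q,z)-v_p(q,z)|\le C|q|^{m+1}
\]
with $C$ independent of $p$ and $z$. Thus the $(m+1)^{\rm st}$ difference
quotients of $v$ in each of the variables $p_j$ are bounded. Since $m$ is
arbitrary, all the unmixed derivatives of $v$ are locally bounded functions. By
elliptic regularity for the sum of the unmixed derivatives of a large even
order, $v$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{IntroLevel}]
Apply Theorem~\ref{IntroSmooth} to $M^s=\{u_0=s\}$. By Corollary~\ref{unique},
$\MM^s=\{u=s\}$. By avoidance, the slices of $\MM^s$ and $\MM^{s'}$ stay at
distance at least $c|s-s'|$ from each other, so $\partial v/\partial s\ne0$.
Now use the implicit function theorem.
\end{proof}

\section{The Linearized Flow}

Subsolutions in this section are upper semicontinuous, and the inequalities are
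meant in the viscosity sense.

\begin{theorem}\label{weights}
For each $N\ge2$, there is a function $W$ of order $N$ on $\Rr$ such that
\[
     W\ge h^N\quad\text{and}\quad \PP W\ge h^{N+2}.
\]
The bounds on $W$ and its derivatives are uniform over the cylindrical family.
\end{theorem}

Note that $H^N$ itself will not do. Where $H>0$,
\[
    \PP(H^N)=(N-1)H^N\left(|A|^2-N\frac{|\nabla H|^2}{H^2}\right).
\]
This is positive on a cylinder, but for large $N$ it is negative on part of any
cap.

\begin{proof}
For $\lambda>0$, let $\mathcal S_\lambda$ be the set of bounded, compactly
supported functions $V\ge0$ on $\Rr$ such that
\[
   \PP V+\lambda V\le h^{N+2}\ \text{ for $t>0$},
   \qquad V\le h^N\ \text{ for $t=0$}.
\]
We claim that there are $\lambda$ and $C$ such that $V\le Ch^N$ for all
$V\in\mathcal S_\lambda$ and all flows in the family.

If not, there are $\lambda_i\to\infty$ and functions
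$V_i\in\mathcal S_{\lambda_i}$, on flows in the family, for which
$S_i=\max V_i/h^N$ tends to infinity. The maximum is attained at a point $X_i$
with $t>0$, where $S_ih^N$ touches $V_i$ from above. Since
$|\PP(h^N)|\le Ch^{N+2}$, we get
\[
     \lambda_i\le(C+1/S_i)\,h(X_i)^2.
\]
Thus $h(X_i)\to\infty$. Dilate as in Proposition~\ref{structure}(3), and divide
$V_i$ by $S_ih(X_i)^N$. Because $\lambda_iV_i\ge0$ and $S_i\to\infty$, the
upper relaxed limit $V$ of these functions satisfies
\[
    \PP V\le0,\qquad 0\le V\le H^N,\qquad V(0,0)=1
\]
on the limit flow. This is impossible by Lemma~\ref{liouville} below, so the
claim is proved.

Let $W_0$ be the supremum of the functions in $\mathcal S_\lambda$. By Perron's
method, $W_0$ is a solution of $\PP W_0+\lambda W_0=h^{N+2}$ with initial value
$h^N$, and by the claim, $W_0\le Ch^N$. By Proposition~\ref{structure}(1), a
bump function of height $c\,h(X)^N$, supported in a parabolic ball of radius
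comparable to $1/h(X)$ about $X$, belongs to $\mathcal S_\lambda$ if $c$ is
small. Thus $W_0\ge ch^N$. The Schauder estimates in the same balls show that
$W_0$ has order $N$. Let $W$ be a large multiple of $e^{\lambda t}W_0$.
\end{proof}

We now prove the lemma that was used above.

\begin{lemma}\label{liouville}
Consider a smooth, properly embedded mean curvature flow defined for $t\le0$,
on which $0<H\le H_*<\infty$ and $|\nabla H|\le CH^2$. If $N>1$, $\PP V\le0$,
and $0\le V\le H^N$, then $V\equiv0$.
\end{lemma}

\begin{proof}
Let $\QQ=\partial_t-\Delta-2\nabla\log H\cdot\nabla$. Since $\PP H=0$, we have
$\QQ(f/H)=(\PP f)/H$ for every $f$. Thus $q=V/H$ satisfies
\[
    \QQ q\le0,\qquad q\le H^{N-1}.
\]
Also $\QQ(1/H)=-|A|^2/H$, and so
\[
    \QQ(H^{-2})=-2\frac{|A|^2}{H^2}-2|\nabla(H^{-1})|^2\le-\frac2n.
\]
Fix $\eta>0$. On the set $\{H\ge\eta\}$, the function
$\psi=1+\eta^{-2}-H^{-2}$ satisfies
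\[
   1\le\psi\le1+\eta^{-2},\qquad \QQ\psi\ge a\psi,
   \qquad\text{where } a=\frac{2}{n(1+\eta^{-2})}.
\]
The drift $\nabla\log H$ is bounded, so there is a $C'$ for which
$\QQ(\sqrt{1+|x|^2}+C't)>0$. For $S>0$ and $\eps>0$, let
\[
   B=\eta^{N-1}+H_*^{N-1}e^{-a(t+S)}\psi
      +\eps\big(\sqrt{1+|x|^2}+C'(t+S)\big).
\]
Then $\QQ B>0$ on $\{H\ge\eta,\ -S\le t\le0\}$. Furthermore, $B\ge q$ where
$H=\eta$, where $t=-S$, and where $|x|$ is large. By the maximum principle,
$q\le B$ on that set. Letting $\eps\to0$ and then $S\to\infty$ gives
$q\le\eta^{N-1}$ on $\{H\ge\eta\}$, and the same inequality holds trivially on
$\{H<\eta\}$. Now let $\eta\to0$.
\end{proof}

The example $V=H$ shows that the lemma fails for $N=1$.

\begin{corollary}\label{linear}
\leavevmode
\begin{enumerate}[\upshape (1)]
\item Suppose $\PP f\le0$ on $\Rr$, $f\le0$ at $t=0$, and $f\le Ch^a$ for some
$a$. Then $f\le0$.
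\item If $F$ has finite order and $g$ is smooth on $M$, then there is a unique
$f$ of finite order with $\PP f=F$ and $f(\cdot,0)=g$. Its bounds depend only on
the family and on the bounds for $F$ and $g$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $W$ as in Theorem~\ref{weights} with $N>a$. If $f$ is positive
somewhere, then $f/W$ attains a positive maximum $S$ at a point with $t>0$.
There $SW$ touches $f$ from above, which is impossible since $\PP W>0$.

For (2), choose $N$ so that $F$ has order $N+2$. Large positive and negative
multiples of $W$ are a supersolution and a subsolution, and Perron's method
gives a solution between them. It has order $N$ by the Schauder estimates, and
it is unique by (1).
\end{proof}

\section{Barriers}\label{barrier-section}

In this section we prove an abstract statement, Theorem~\ref{trap}, of which
both parts of Theorem~\ref{main} are special cases. It says that an approximate
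solution need only be accurate where the curvature is not too large.

\begin{theorem}\label{trap}
Let $N\ge2$ and let $W$ be as in Theorem~\ref{weights}. There are positive
constants $K$, $\Lambda_1$, and $c$ with the following property. Suppose that
$\Lambda\ge\Lambda_1$, that $\eps>0$, and that
\[
    \sigma:=\eps\Lambda^{N-1}\le c\Lambda^{-2}.
\]
Let $P$ be a smooth function on $\Rr$ such that, on $\{h\le K\Lambda\}$,
\begin{equation}\label{approximate}
   \|P\|\le c,\qquad |P|\le c\,\sigma\Lambda,\qquad
   |\PP P-Q(P)|\le\tfrac12\eps h^{N+2}.
\end{equation}
Let $Z$ be a weak set flow whose initial set lies in the tube and satisfies
\begin{equation}\label{first-condition}
     |r-P|<\eps W.
\end{equation}
Then each point of $Z$ with $t\le T$ either lies in the tube over
$\{h\le K\Lambda\}$ and satisfies~\eqref{first-condition}, or else is obtained
from a point of $\MM$ with $h>K\Lambda/2$ by a time translation of size less
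than $\sigma$.
\end{theorem}

\begin{proof}
Let $W\le C_1h^N$ and put $K=100C_1$. Choose $\Lambda_1$ so that $\Lambda_1/K$
exceeds $h_0$ and exceeds the values of $h$ at time $0$. The constant $c$ will
be small, depending on $K$. For a point in the tube, $h$ will denote the value
at its base point.

First we check that the two sides of~\eqref{first-condition} are strict
barriers. On $\{h\le K\Lambda\}$,
\[
    \|\eps W\|\le C\eps h^{N+1}\le CK^{N+1}c,
\]
so by~\eqref{Q-estimate} and~\eqref{approximate},
$|Q(P\pm\eps W)-Q(P)|\le\frac14\eps h^{N+2}$ if $c$ is small. Thus
\begin{equation}\label{strict}
   \PP(P+\eps W)>Q(P+\eps W),\qquad \PP(P-\eps W)<Q(P-\eps W).
\end{equation}

Next we compare~\eqref{first-condition} with the condition
\begin{equation}\label{second-condition}
     |\theta|<\sigma.
\end{equation}
If $c$ is small, then translating a point of $\MM$ with $h\le2K\Lambda$ by a
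time at most $\sigma$ gives a point of the tube, and it changes $h$ by a factor
of less than $1.1$. Also $|P|\le\sigma h/100$ where
$\Lambda/K\le h\le K\Lambda$, and
\[
   (h/\Lambda)^{N-1}\le\frac{\eps W}{\sigma h}\le C_1(h/\Lambda)^{N-1}.
\]
Therefore, by~\eqref{time-and-distance}:
\begin{enumerate}[\upshape (i)]
\item Where $\Lambda/K\le h\le3\Lambda/K$, the inequality $|r-P|\le\eps W$
implies $|r|\le\sigma h/20$, and hence implies~\eqref{second-condition}.
\item Where $K\Lambda/3\le h\le K\Lambda$, the inequality $|\theta|\le\sigma$
implies $|r-P|\le3\sigma h$, and hence implies~\eqref{first-condition}.
\end{enumerate}

Let $\NN'$ be the set of points in the tube with $h\le K\Lambda$ that
satisfy~\eqref{first-condition} and that, if $h\ge2\Lambda/K$, also
satisfy~\eqref{second-condition}. Let $\NN''$ be the set of points obtained
from points of $\MM$ with $h>K\Lambda/2$ by time translations of size less than
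$\sigma$. By (i) and (ii), the set $\NN=\NN'\cup\NN''$ is relatively open in
$\{0\le t\le T\}$, and each of its boundary points is of at least one of the
following kinds:
\begin{enumerate}[\upshape (a)]
\item The point lies in the tube with $h<K\Lambda/3$ and $|r-P|=\eps W$, and
nearby points of $\NN$ satisfy~\eqref{first-condition}.
\item The point has $|\theta|=\sigma$, and nearby points of $\NN$
satisfy~\eqref{second-condition}.
\end{enumerate}

It suffices to show that $Z\cap\{t\le T\}\subset\NN$. This holds at time $0$.
Suppose that $t_1\le T$ is the first time at which it fails. The points of $Z$
at time $t_1$ are limits of earlier points, so they lie in $\overline\NN$.
By~\eqref{strict}, none of them is of kind (a). Thus those that are not in
$\NN$ form a nonempty compact set of points of kind (b). Let $\Sigma$ be the
subset where $\theta=\sigma$; we may assume that it is nonempty, the case
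$\theta=-\sigma$ being the same.

Let $U$ be a small spatial neighborhood of $\Sigma$, and let $\eta>0$ be small.
In $\overline U\times[t_1-\eta,t_1]$, the set $\{\theta=\sigma\}$ is a time
translate of $\MM$, so it is a weak set flow, and it meets $Z$ exactly in
$\Sigma$. This contradicts the avoidance principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For (1), apply Theorem~\ref{trap} with $N=2$, $P=0$, $\Lambda=\Lambda_1$, and
$\eps=2\delta$. (If $\delta=0$, let $\eps\to0$.)

For (2), equate coefficients of $q^\alpha$ in $\PP f=Q(f)$. Since $Q$ vanishes
to second order, we get $\PP f_\alpha=F_\alpha$, where $F_\alpha$ is a
polynomial in the $f_\beta$ with $|\beta|<|\alpha|$ and their first two
derivatives, with coefficients of finite order. By Corollary~\ref{linear}(2)
and induction, the $f_\alpha$ exist and are unique. Suppose that those with
$|\alpha|\le m$ all have order $a\ge2$.

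Let $\delta=|q|$. Then $\|P_q\|\le C\delta h^{a+1}$. Wherever this quantity is
small, Taylor's theorem in the variable $q$ gives
\[
    |\PP P_q-Q(P_q)|\le C_2\,h\,(\delta h^{a+1})^{m+1}.
\]
Increase $C_2$ so that $|g_q-P_q|\le C_2\delta^{m+1}$ at time $0$. Let
\[
    N=(m+1)(a+2),\qquad \eps=2C_2\delta^{m+1},
\]
and define $\Lambda$ by $\eps\Lambda^{N+1}=c$, so that $\sigma=c\Lambda^{-2}$.
As $\delta\to0$, we have $\Lambda\to\infty$ and $\delta\Lambda^{a+2}\to0$.
Hence for small $\delta$, all three inequalities in~\eqref{approximate} hold
with $P=P_q$, and the graph of $g_q$ satisfies~\eqref{first-condition}. For
small $\delta$, the second alternative in Theorem~\ref{trap} cannot occur in
the tube over $\{h\le\Lambda_0\}$. Thus
$|r-P_q|<\eps W\le C\Lambda_0^N\delta^{m+1}$ there.
\end{proof}

\section{Flows with Surgery}\label{surgery-section}

Let $K(0)$ be a compact region with smooth boundary and with $H>0$, and let
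$K(t)=\{u\ge t\}$ be its mean curvature flow, $u$ being the arrival time. We
take $\nu$ to point inward, and we take $T$ beyond the extinction time.

\begin{definition}
A family of compact regions $K'(t)$ with $K'(0)=K(0)$ is a \emph{flow with
$\rho$-surgery} if its boundary moves smoothly by mean curvature except at
finitely many times. At each of those times, the region is replaced by a
subregion that contains every closed ball of radius $\rho$ lying in the old
region.
\end{definition}

The flows constructed in \cite{HS,BH,HK-Surgery} are of this kind, with $\rho$
a constant multiple of the largest curvature scale at which they cut or
discard; compare \cite{Lauer}.

\begin{theorem}\label{surgery}
Let $E$ be a compact set of regular points of the flow $\partial K(\cdot)$. For
every $m$ there is a $C$ such that, for small $\rho$, every flow with
$\rho$-surgery satisfies
\[
    \dist(x,\partial K'(t))\le C\rho^m\qquad\text{for all }(x,t)\in E.
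\]
\end{theorem}

\begin{proof}
By avoidance, $K'(t)\subset K(t)$. We begin with Lauer's argument. Choose
$\sigma=C\rho$ so that $K(\sigma)$ is at distance at least $2\rho$ from
$\partial K(0)$. Then
\begin{equation}\label{lauer}
   \text{the $2\rho$-neighborhood of $K(t+\sigma)$ lies in $K'(t)$}
\end{equation}
for all $t$. Indeed, this is preserved between surgeries by avoidance, and it
is preserved at surgeries because the neighborhood is a union of $\rho$-balls.

Here $H$ is comparable to $h$ everywhere, so after decreasing $c_0$, there is a
$c_1>0$ such that
\[
    u(x+r\nu)\ge t+c_1r/h\qquad\text{for }0\le r\le c_0/h.
\]
Let $W$ be as in Theorem~\ref{weights} with $N=2m+1$, and let
\[
    \Lambda=c_2\rho^{-1/2},\qquad \eps=c_1^{-1}\sigma(\Lambda/2)^{1-N}.
\]
If $c_2$ is small, then $\|\eps W\|\le Cc_2^2$ on $\{h\le\Lambda\}$. As in the
proof of~\eqref{strict}, it follows that $\PP(\eps'W)>Q(\eps'W)$ there for
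$\eps\le\eps'\le2\eps$. Let
\[
    D(t)=\{x+r\nu:\ (x,t)\in\Rr,\ h\le\Lambda,\ \eps W\le r\le c_0/h\}.
\]
By the choice of $\eps$ and $c_2$, the points of $D(t)$ with $h\ge\Lambda/2$ or
with $r\ge c_0/(2h)$ lie in $K(t+\sigma)$. Call the remaining points
\emph{exposed}.

We claim that $D(t)\subset K'(t)$ for all $t$. This is true at time $0$. Suppose
that it fails during an interval between surgeries, but holds at the start of
that interval. Then for some $\eps'$ slightly greater than $\eps$, there is a
first time at which $\partial K'(t)$ meets
$\{h\le\Lambda,\ \eps'W\le r\le c_0/h\}$. By~\eqref{lauer}, the contact occurs
at an exposed point, and therefore on the graph $r=\eps'W$. That is impossible,
since the graph is a strict barrier. At a surgery time, the points that are not
exposed survive by~\eqref{lauer}. Each exposed point lies in a ball of radius
$\rho$ contained in $D(t)$, because the graph $r=\eps W$ has curvature at most
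$C\Lambda$ and $\rho\Lambda\to0$. So the exposed points survive as well, and
the claim is proved.

Thus for $(x,t)\in E$, the segment from $x$ to $x+\eps W\nu$ meets
$\partial K'(t)$. Its length is at most $C\eps\le C\rho^{(N+1)/2}\le C\rho^m$.
\end{proof}

\section{The Instability of the Other Singularities}\label{instability-section}

\begin{proof}[Proof of Theorem~\ref{IntroStable}]
Suppose that (1) holds. As in the proof of Theorem~\ref{IntroSmooth}, the flows
of the $M^s$ with $s\ge0$ small form a cylindrical family, and their tracks are
the $Z^s$ up to time $T$. Applying Theorem~\ref{main}(1) to $\MM$ and to $Z^s$
gives (2). Trivially (2) implies (3).

Now suppose that (3) holds but (1) does not. By Proposition~\ref{BL}(2), the
non-cylindrical singular points form a closed set, so there is a first time
$T_1\in(0,T]$ at which one occurs. The results of the preceding sections apply
on every interval $[0,t_2]$ with $t_2<T_1$. In this proof, $\Rr$ denotes the
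set of regular points with $t<T_1$, and constants are independent of $t_2$
unless we say otherwise. We will show that the flow is noncollapsed relative to
$1+|H|$ on $\Rr$, and then that this forces the singularities at time $T_1$ to
be cylindrical.

\smallskip
\emph{Step 1: A positive supersolution.}
For $X=(x,t)\in\Rr$, let $d_i(X)$ be the least $|r|$ such that
$(x+r\nu,t)\in Z^{s_i}$, or $\infty$ if there is no such $r$. Let
\[
    w(X)=\liminf_{i\to\infty,\ X'\to X}\frac{d_i(X')}{s_i}.
\]
By avoidance, $d_i\ge s_i$. By (3), there is a point of $Z^{s_i}$ within $Cs_i$
of $X$. Since the surface moves with speed $|H|$, the normal coordinate of that
point is at most $Cs_i(1+|H(X)|)+o(s_i)$. Thus
\begin{equation}\label{w-bounds}
    1\le w\le C(1+|H|).
\end{equation}

We claim that $\PP w\ge0$ in the viscosity sense. Suppose that $\phi$ is smooth
and that $w-\phi$ has a strict local minimum $0$ at $X$. Along a subsequence,
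there are $X_i\to X$ and $a_i\to0$ such that $d_i\ge s_i(\phi+a_i)$ near $X$,
with equality at $X_i$. Then $Z^{s_i}$ touches one of the graphs
$r=\pm s_i(\phi+a_i)$ from the side away from $\MM$. Since $Q$ is quadratic,
$\PP(\phi+a_i)\ge-O(s_i)$ at $X_i$. Letting $i\to\infty$ proves the claim.

\smallskip
\emph{Step 2: Noncollapsing.}
For $(x,t)\in\Rr$, let
\[
    k(x,t)=\sup\left\{\frac{2|(y-x)\cdot\nu|}{|y-x|^2}:\
      (y,t)\in\MM,\ y\ne x\right\}.
\]
This function is upper semicontinuous. We claim that $\PP k\le0$. For smooth
flows, this is proved in \cite{ALM}. We repeat the computation because the
point $y$ may now be singular.

Suppose that a smooth function $\phi$ touches $k$ from above at $(x,t)$. If
$k(x,t)$ is the absolute value of a principal curvature, then $\PP\phi\le0$
follows from the evolution equation $(\partial_t-\Delta)A=|A|^2A$. Otherwise
the supremum is attained at some $y\ne x$. Put $\omega=y-x$, and choose the
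sign of $\nu$ so that $\omega\cdot\nu>0$. The function
\[
    E(x',y',t')=\tfrac12\phi(x',t')|y'-x'|^2-(y'-x')\cdot\nu(x',t')
\]
is nonnegative for $(x',t')\in\Rr$ near $(x,t)$ and $(y',t')\in\MM$, and it
vanishes at $(x,y,t)$. Let $e_1,\dots,e_n$ be principal directions at $x$, with
curvatures $\kappa_j\le\phi$. Let $e_j^*$ be the reflection of $e_j$ in
$\omega^\perp$. The $e_j^*$ span the hyperplane orthogonal to the unit vector
$\nabla_yE=\phi\omega-\nu$. From $\nabla_xE=0$ we get
\[
    |\omega|^2\,\nabla_j\phi=2(\phi-\kappa_j)\,\omega\cdot e_j,
\]
and in particular $\nabla\phi\cdot\omega\ge0$. Using this and
$(\partial_t-\Delta)\nu=|A|^2\nu$, one finds that
\begin{align*}
  (\partial_t-\Delta_x)E
     &=\tfrac12|\omega|^2\PP\phi+2\nabla\phi\cdot\omega-n\phi+2H,\\
  \textstyle\sum_j\nabla_y\nabla_yE(e_j^*,e_j^*)&=n\phi,\\
  \textstyle\sum_j\nabla_x\nabla_yE(e_j,e_j^*)&=H-n\phi.
\end{align*}
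Define $x'(y',t')$ by applying $\exp_x$ to
$\sum_j((y'-y)\cdot e_j^*)e_j$ and then following the normal trajectory to time
$t'$. The function $F(y',t')=E(x'(y',t'),y',t')$, restricted to $\MM$, has a
local minimum at $(y,t)$. By~\eqref{barrier},
\[
   0\ge(\partial_t-\Delta_x)E-n\phi-2(H-n\phi)
     =\tfrac12|\omega|^2\PP\phi+2\nabla\phi\cdot\omega.
\]
Thus $\PP\phi\le0$, as claimed.

Choose $C_0$ so that $k\le C_0$ for $t$ near $0$. Then $k-C_0w$ is a
subsolution that is nonpositive near $t=0$. By Proposition~\ref{structure}(1),
it is bounded above by a multiple of $h$ on each interval $[0,t_2]$. (The
multiple may depend on $t_2$.) By Corollary~\ref{linear}(1), $k\le C_0w$. Hence
by~\eqref{w-bounds},
\begin{equation}\label{noncollapsed}
    k\le C(1+|H|)\qquad\text{on }\Rr.
\end{equation}

\smallskip
\emph{Step 3: The tangent flows at time $T_1$.}
Let $X$ be a non-cylindrical singular point at time $T_1$. By Huisken's
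monotonicity formula, we can choose parabolic dilations about $X$, by factors
$\lambda_i\to\infty$, whose time $-1$ slices $M_i$ converge to the time $-1$
slice $V$ of a tangent flow, and for which $H+\frac12x\cdot\nu\to0$ in
$L^2_{\rm loc}$. For suitable $\eps_i\to0$, the set $G_i$ of regular points of
$M_i$ where $|H+\frac12x\cdot\nu|\le\eps_i$ contains all but $o(1)$ of the
measure of $M_i$ in each ball. By~\eqref{noncollapsed},
\begin{equation}\label{balls}
   |(y-x)\cdot\nu(x)|\le C\big(|x\cdot\nu(x)|+o(1)\big)\,|y-x|^2
   \qquad(x\in G_i,\ y\in M_i).
\end{equation}

It follows that in a ball of small radius $r$ about any given point, $G_i$ lies
in a graph with Lipschitz constant $O(r)$. Thus $V$ has density $1$ at every
point of its support. By Allard's theorem, $V$ is a smooth, properly embedded
shrinker of multiplicity one.

Every $x\in\spt V$ is a limit of points of $G_i$. Thus~\eqref{balls} holds,
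without the $o(1)$, for all $x,y\in\spt V$, the limit of the normals being
necessarily normal to $V$. If $x\cdot\nu(x)=0$ at some point, then $\spt V$
lies in a hyperplane. In that case $X$ has Gaussian density $1$, so it is
regular, which is a contradiction.

Thus the mean curvature $-\frac12x\cdot\nu$ of $V$ vanishes nowhere. By
\cite[Theorem~0.17]{CM-Generic}, each component of $V$ is a rotation of some
$\Ss^j(\sqrt{2j})\times\RR^{n-j}$ with $j\ge1$. No two such hypersurfaces are
disjoint, so $V$ has only one component. Hence $X$ is cylindrical, and again we
have a contradiction.
\end{proof}

\end{document}
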